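\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newenvironment{Proof}{\par\noindent{\it Proof.}}{{\unskip\nobreak\hfill{\it QED.}}\par\vskip 9pt}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Fact}[Thm]{Fact}
\newtheorem{Cor}{Corollary}[Thm]
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\F}{{\mathbb F}_2}
\newcommand{\one}{\mathbf 1}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bI}{\mathbf I}
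\newcommand{\bK}{\mathbf K}
\newcommand{\bM}{\mathbf M}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\bY}{\mathbf Y}

\title[L-S categories of symplectic groups]{L-S categories of symplectic groups of high rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $\cat(Sp(n)) \geq 9n/8$ for all $n \geq 2$, using the action of complex conjugation on the Morava $K$-theory of $\Omega Sp(n)$ at a height of about $\log_2 n$.
Thus the L-S category of $Sp(n)$ exceeds the rank by an amount at least linear in $n$, which improves the bound $n+2$ of Iwase and Mimura \cite{IM}.
For quaternionic Stiefel manifolds, the same argument gives $\cat(Sp(n)/Sp(n-r)) \geq r+(2r-n)/12$ whenever $2r-n \geq 2$.
\end{abstract}

\maketitle

\section{Introduction}
\par\noindent
{\sc All spaces} considered here are CW complexes up to homotopy, and the L-S category is normalised: $\cat X \leq k$ means that $X$ is a union of $k+1$ open sets whose inclusions are null-homotopic.
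A smooth function on a closed manifold $X$ has more than $\cat X$ critical points.

The first problem on Ganea's list \cite{Ganea} asks for the L-S category of familiar manifolds, such as Lie groups and Stiefel manifolds.
Singhof \cite{Singhof1} showed that the category of $SU(n)$ is its rank.
The rank and the ordinary cup-length of $Sp(n)$ are both $n$, but here the category is larger:
$\cat(Sp(2))=3$ by Schweitzer \cite{Schweitzer}, and $\cat(Sp(3))=5$ by Fern\'andez-Su\'arez, G\'omez-Tato, Strom and Tanr\'e \cite{FGST} and by Iwase and Mimura \cite{IM}.
Singhof \cite{Singhof2} proved $\cat(Sp(n)) \geq n+1$ for $n \geq 2$.
The best published general bounds known to us are
$$
n+2 \leq \cat(Sp(n)) \leq n(n+1)/2 \qquad (n \geq 3),
$$
due to Iwase and Mimura \cite{IM} and to Mac\'ias-Virg\'os and Pereira-S\'aez \cite{MP}, respectively (see \cite{MT} for a recent account).

The formula $\cat(Sp(n))=2n-1$, recorded in \cite{IM} as an old conjecture, predicts in particular that the category exceeds the rank by a positive proportion of $n$.
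We prove this part of the prediction.

\begin{Thm}\label{thm:main}~
$\cat(Sp(n)) \geq 9n/8$ for all $n \geq 2$.
More precisely, if $m$ is a power of $2$ with $7m \leq n < 14m$, then
$$
\cat(Sp(n)) \geq n+\left\lceil \frac{n+m-2}{8} \right\rceil .
$$
\end{Thm}

Here and below $1$ counts as a power of $2$.
For $n=7{\cdot}2^j$ the bound is $8n/7$.
Some values are as follows:
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$n$ & $17$ & $28$ & $56$ & $100$ & $1000$
\\\hline
{\small Bound of \cite{IM}} & $19$ & $30$ & $58$ & $102$ & $1002$
\\\hline
{\small Theorem \ref{thm:main}} & $20$ & $32$ & $64$ & $114$ & $1141$
\\\hline
\end{tabular}
\end{center}
\smallskip

Let $X_{n,r}=Sp(n)/Sp(n-r)$ for $1 \leq r \leq n$.
Nishimoto \cite{Nishimoto} proved $\cat(X_{n,r})=r$ for $2r-n \leq 0$.
Kishimoto \cite{Kishimoto} obtained the lower bounds $r+1$ for $2r-n \geq 2$ and $r+2$ for $2r-n \geq 4$.
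We show that the excess over $r$ grows at least linearly with the distance from Nishimoto's range.

\begin{Thm}\label{thm:stiefel}~
$\cat(X_{n,r}) \geq r+(2r-n)/12$ for $2r-n \geq 2$.
\end{Thm}

Both theorems come from one estimate.
Given a power $m$ of $2$, let
$$
J=\{\, i \in {\mathbb Z} \mid m+n-r \leq i < m+n \,\}.
$$
A {\it chain of length $\ell$} is a maximal subset of $J$ of the form $\{i,2i,\dots,2^{\ell-1}i\}$.
The chains partition $J$, and we put
$$
w=\sum_{\text{chains}} \min\{2^{\ell}-1,\,8\}.
$$

\begin{Thm}\label{thm:general}~
$\cat(X_{n,r}) \geq \min\{\,w-8(u-1),\ r+2u\,\}$ for every integer $u$ with $1 \leq u \leq 2m-1$.
\end{Thm}

The idea is the following.
Let $2m=2^h$.
On the Morava $K$-theory of $\Omega X_{n,r}$ of height $h$, complex conjugation acts as the negation of Witt vectors, one vector for each chain.
As a result, the top class of $X_{n,r}$ has bar filtration at least $w$ in Tate cohomology, instead of $r$.
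This is only an algebraic statement, and topology adds higher differentials which we do not compute.
We show that each of them costs at most $8$ units of bar filtration.
The gap in the coefficients of Morava $K$-theory allows this step to be made $2m-1$ times.

The use of the bar filtration to bound the category goes back to Toomer \cite{Toomer}, and Iwase and Kono \cite{IK} combined it with cohomology operations.
The use of a Gorenstein property to single out the top class is modelled on F\'elix, Halperin and Thomas \cite{FHT}.
We pass between algebra and topology by filtered modules, in the manner of \cite{GIKR,Pstragowski}, and by the ghost lemma (see \cite{Christensen}).

\begin{Rem}~
The proof uses only a stable section of the Ganea fibration.
Unlike the argument of \cite{IM}, it gives no bound for the weak category.
We do not claim that the constants are sharp.
\end{Rem}

We do not determine $\cat(Sp(n))$, and we prove no new upper bound.
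A linear upper bound is expected in \cite{MT}.
The following extension of that expectation would mean that Theorems \ref{thm:main} and \ref{thm:stiefel} have the correct order of magnitude.

\begin{Conj}~
There is a constant $c$ such that $\cat(X_{n,r}) \leq r+c\,(2r-n)$ whenever $2r \geq n$.
\end{Conj}

\section{The involution on $K_*(\Omega X_{n,r})$}\label{sec:involution}
\par\noindent
We fix $X=X_{n,r}$ and $m=2^{h-1}$, and write
$$
b=n-r,\qquad N=m+n,\qquad d=\dim X=\sum_{i=b}^{n-1}(4i+3).
$$
Let $\gamma$ generate the group $C_2$ of order two.
A spectrum with $C_2$-action means a functor from $BC_2$ to the $\infty$-category of spectra.
Let $x \in MU^2({\mathbb C}P^{\infty})$ be the orientation and $\bar{x}=[-1](x)$ its formal inverse.
We recall the following from Hu and Kriz \cite{HK} (see also \cite{HHR}).

\begin{Fact}\label{fact:real}~
Complex conjugation makes $MU$ an $E_\infty$-ring spectrum with $C_2$-action.
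The element $\gamma$ acts on $MU_{2i}$ by $(-1)^i$, and $\gamma x=-\bar{x}$.
Every element of $MU_{2i}$ is represented by an equivariant map from the one-point compactification of ${\mathbb C}^i$.
\end{Fact}

So we may equivariantly kill $2$ and all polynomial generators of $MU_*$ except the one in degree $2(2^h-1)$, and invert that one.
This gives Real Morava $K$-theory \cite{HK}: an $MU$-module $K$ in spectra with $C_2$-action, with a module map $MU \to K$, such that
$$
K_*=\F[v^{\pm1}],\qquad |v|=4m-2,\qquad [2](x)=vx^{2m}+\cdots \ \text{ over } K_*.
$$
No multiplication on $K$ will be used.

We call a space {\it even} if its integral homology is free, of finite type and concentrated in even degrees.
For an even space $Z$, the module $MU_*(Z)$ is free and $K_*(Z)=K_* \otimes_{MU_*} MU_*(Z)$.
By induction on $r$ with the Serre spectral sequence, $\Omega X$ is even and has the homology groups of $\prod_{i=b}^{n-1}\Omega S^{4i+3}$.
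Thus
$$
U=K_*(\Omega X)
$$
is an augmented $K_*$-algebra, and $\gamma$ acts on it as a $K_*$-algebra automorphism.

Let $O_\ell=\F[z_0,\dots,z_{\ell-1}]$, with the involution $\gamma$ which sends the $2$-typical Witt vector $(z_0,\dots,z_{\ell-1})$ to its negative.
It preserves the {\it weight}, where $z_j$ has weight $2^j$.

\begin{Prop}\label{prop:witt}~
$U$ is a polynomial algebra over $K_*$ on generators of degrees $4i+2$, $b \leq i<n$.
As an augmented algebra with involution, it is the tensor product over all chains in $J$ of the algebras $K_*\otimes O_\ell$, where $|z_j|=2^{j+2}i$ for the chain $\{i,\dots,2^{\ell-1}i\}$.
\end{Prop}
\begin{Proof}~
Firstly, we describe $MU_*(\Omega Sp(n))$.
This algebra was determined by Kozima \cite{Kozima}; we derive the form that we need.
By Bott \cite{Bott1,Bott2}, we have $\Omega SU \simeq BU$ and
$$
MU_*(\Omega SU(2n))=MU_*[\beta_1,\dots,\beta_{2n-1}] \subset MU_*[\beta_1,\beta_2,\dots]=MU_*(BU),
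$$
where $\beta(x)=1+\sum\beta_ix^i$ is the class of the standard map ${\mathbb C}P^\infty \to BU$ in $(MU{\wedge}BU_+)^0({\mathbb C}P^\infty)$.
Moreover $\Omega Sp \to \Omega SU$ is the fibre of the quaternionification $\pi : BU \to BSp$.

Put $y=x\bar{x}$ and $t=x+\bar{x}$.
These are the Chern classes of the canonical bundle over ${\mathbb H}P^\infty$, so that $t \in MU^*({\mathbb H}P^\infty)=MU^*[[y]]$.
As $y=-x^2+\cdots$, we can write uniquely
$$
\beta(x)=\alpha(y)\,(1+x\,g(y)),\qquad \alpha=1+\sum_{i\geq1}\alpha_iy^i,\qquad g=\sum_{i\geq0}g_iy^i .
$$
Here $|g_i|=4i+2$, and the change of generators from $\beta_1,\beta_2,\beta_3,\dots$ to $g_0,\alpha_1,g_1,\dots$ is triangular.

Since all spaces involved are even, the Leray-Hirsch theorem identifies $MU_*(\Omega Sp)$ with the set of $z \in MU_*(BU)$ such that $(1{\otimes}\pi_*)\Delta z=z{\otimes}1$.
We have $\Delta\beta=\beta{\otimes}\beta$, and $\pi_*\beta$ is a series in $y$, because ${\mathbb C}P^\infty \to BSp$ factors through ${\mathbb H}P^\infty$.
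So the coaction multiplies both $\alpha$ and $\alpha g$ by $\pi_*\beta$, and each $g_i$ lies in $MU_*(\Omega Sp)$.
Comparing the ranks of these direct summands of $MU_*(BU)$, we get $MU_*(\Omega Sp)=MU_*[g_0,g_1,\dots]$.

By evenness again, $MU_*(\Omega Sp(n))$ is a direct summand of $MU_*(\Omega Sp)$.
It lies in $MU_*(\Omega SU(2n))$, hence in $MU_*[g_0,\dots,g_{n-1}]$, and the ranks show that it equals the latter.
The map to $MU_*(\Omega X)$ is onto and kills $g_0,\dots,g_{b-1}$, which come from $\Omega Sp(b)$.
One more comparison of ranks gives
$$
U=K_*[g_b,\dots,g_{n-1}].
$$

Secondly, we compute the involution.
The class $\beta(x)$ comes from a map of spaces, so it is fixed by $\gamma$.
Over $K_*$, with $\gamma$ applied to coefficients only, this says that $(\gamma\beta)(x)=\beta(\bar{x})=\alpha\,(1+tg+xg)$.
Hence $\gamma g=g/(1+tg)$, that is,
\begin{equation}\label{eq:inverse}
\gamma(1+tg)=(1+tg)^{-1}.
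\end{equation}
Since $\bar{x}=x+vx^{2m}+\cdots$ over $K_*$, we have $t=vy^m+\cdots$.
Thus, over $U$, the series $tg$ is defined modulo $y^N$ and is divisible by $y^{m+b}$, and its coefficients of $y^i$ for $i \in J$ are polynomial generators of $U$.
Let $\mathrm{AH}$ be the Artin-Hasse exponential at $2$.
There are unique $\xi_i \in U$ with
$$
1+tg \equiv \prod_{i\in J}\mathrm{AH}(\xi_iy^i) \pmod{y^N},
$$
and they are again polynomial generators, with $|\xi_i|=4i$.
For a chain $\{i,\dots,2^{\ell-1}i\}$ we have $2^\ell i \geq N$.
So $(z_j) \mapsto \prod_j \mathrm{AH}(z_jy^{2^ji})$ is a homomorphism from the additive group of Witt vectors of length $\ell$ to the units modulo $y^N$ (see Chapter V of \cite{Serre}).
By \eqref{eq:inverse} and uniqueness, $\gamma$ sends $(\xi_i,\xi_{2i},\dots,\xi_{2^{\ell-1}i})$ to its negative.
\end{Proof}

For a vector space $Y$ over $\F$ with involution, let $\widehat{H}(Y)=\ker(1+\gamma)/\operatorname{im}(1+\gamma)$.

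\begin{Lem}\label{lem:tate}~
$\widehat{H}(O_1)=\F[z_0]$.
For $\ell \geq 2$, $\widehat{H}(O_\ell)=\F[z_0,\zeta]/(z_0^2)$, where $\zeta=z_{\ell-1}{\cdot}\gamma z_{\ell-1}$ has weight $2^\ell$.
\end{Lem}
\begin{Proof}~
In characteristic $2$, the negative of $(0,\dots,0,z,0,0,\dots)$ is $(0,\dots,0,z,z^2,z^4,\dots)$.
By homogeneity it follows that $\gamma z_0=z_0$, that $\gamma z_1=z_1+z_0^2$, and that $\gamma z_j \equiv z_j+z_{j-1}^2$ modulo the cube of the augmentation ideal.
This settles the case $\ell=1$.

Let $\ell \geq 2$, and filter $O_\ell$ by the powers of its augmentation ideal; this filtration is finite in each weight.
The leading term of $1+\gamma$ is the derivation with $z_0 \mapsto 0$ and $z_j \mapsto z_{j-1}^2$.
With this derivation, $O_\ell$ is the Koszul complex of the regular sequence $z_0^2,\dots,z_{\ell-2}^2$ in $\F[z_0,z_1^2,\dots,z_{\ell-1}^2]$.
So its homology has the basis $z_0^iz_{\ell-1}^{2j}$ with $i \leq 1$.
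These are the leading terms of the invariant elements $z_0^i\zeta^j$.
Hence the spectral sequence of the filtration collapses, and the $z_0^i\zeta^j$ form a basis of $\widehat{H}(O_\ell)$.
Finally, $z_0^2=(1+\gamma)z_1$.
\end{Proof}

\section{The Tate homology of the bar construction}\label{sec:algebra}
\par\noindent
In this section, a {\it complex} is a chain complex $(Y,\partial)$ of graded $K_*$-modules with an involution $\gamma$.
It has a homological degree, written as a subscript, and an internal degree.
Tensor products and $\Hom$ are taken over $K_*$.

The {\it Tate complex} $TY$ is formed separately in each internal degree.
Its elements of homological degree $i$ are the Laurent series $\sum_{p \geq p_0}a^p\theta_p$ with $\theta_p \in Y_{i+p}$, and its differential is $D=\partial+a(1+\gamma)$.
The functor $T$ is exact, and $H_*(TY)$ is the homotopy of the Tate construction $(-)^{tC_2}$ on the generalised Eilenberg-Mac\,Lane spectrum of $Y$.

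A decreasing filtration $F^fY$ gives a spectral sequence $E_i(Y)$.
A class in $E_i^f(Y)$ is represented by $\theta \in TF^fY$ with $D\theta \in TF^{f+i}Y$, and it is zero when $\theta \in TF^{f+1}Y+D(TF^{f-i+1}Y)$.
Each page depends only on the subquotients $F^gY/F^fY$.
As $a$ acts invertibly, we suppress its powers when describing the pages.
Unless another filtration is specified, we put $F^fY=\bigoplus_{s \leq -f}Y_s$, so that $E_1^{-s}(Y)=\widehat{H}(Y_s)$.

\begin{Lem}\label{lem:kunneth}~
For complexes $Y$ and $Y'$ in non-negative homological degrees and for $i \geq 1$, there are natural isomorphisms, compatible with the differentials $d_i$,
$$
E_i(Y{\otimes}Y') \cong E_i(Y){\otimes}E_i(Y'),\qquad
E_i(\Hom(Y,Y')) \cong \Hom(E_i(Y),E_i(Y')).
$$
\end{Lem}
\begin{Proof}~
The product $(a^p\theta)(a^{p'}\theta')=a^{p+p'}\theta{\otimes}\gamma^p\theta'$ satisfies the Leibniz rule for $D$.
So it gives a pairing of spectral sequences, which is bilinear over $K_*[a^{\pm1}]$ from $E_1$ on.
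Together with the evaluation $\Hom(Y,Y'){\otimes}Y \to Y'$, it defines the two comparison maps.
Every graded $K_*[C_2]$-module is a sum of a trivial module and a free module.
A tensor product or $\Hom$ with a free module in either variable has $\widehat{H}=0$, and $\widehat{H}$ commutes with sums and products.
Hence both maps are isomorphisms for $i=1$.
The general case follows by induction, since $\otimes$ and $\Hom$ over a graded field commute with homology.
\end{Proof}

Let $\bar{U}$ be the augmentation ideal of $U$, and let $B=\bigoplus_{s\geq0}\bar{U}^{\otimes s}$ be the reduced bar construction.
By Lemma \ref{lem:kunneth}, each $E_i(B)$ is a coalgebra graded by $s$.

\begin{Prop}\label{prop:bar}~
The differential $d_8$ vanishes on $Q=E_8(B)$.
The graded dual $\Pi$ of $Q$ is the tensor product over all chains of the algebras
$$
K_*[\chi]/(\chi^{2^\ell}) \quad\text{for $\ell \leq 3$},\qquad
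K_*[\chi,\psi]/(\psi^2) \quad\text{for $\ell \geq 4$},
$$
where $\chi$ and $\psi$ have $s=1$.
\end{Prop}
\begin{Proof}~
The term $E_1(B)$ is the bar construction of $\widehat{H}(U)$, so that $E_2(B)=\Tor^{\widehat{H}(U)}(K_*,K_*)$.
The shuffle map for the decomposition in Proposition \ref{prop:witt} is an equivariant map of coalgebras, and is an isomorphism on $E_2$.
By Lemma \ref{lem:kunneth}, it therefore suffices to treat $O_\ell$.

For $\ell=1$, the term $E_2$ is dual to $\F[\chi]/(\chi^2)$, and there are no further differentials.
For $\ell \geq 2$, it is dual to $\F[\chi,\psi]/(\psi^2)$ by Lemma \ref{lem:tate}, where $\chi$ has weight $1$ and $\psi$ has weight $2^\ell$.
Differentials preserve the weight.
In weight $p<2^\ell$ there is only one class, dual to $\chi^p$, and it survives.
In weight $p \geq 2^\ell$ there are two classes, dual to $\chi^p$ and $\chi^{p-2^\ell}\psi$, whose filtrations differ by $2^\ell-1$.
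On the other hand, $\Tor^{O_\ell}(\F,\F)$ is exterior on classes of weights $1,2,\dots,2^{\ell-1}$.
So in weight $p \geq 2^\ell$ the bar construction is a finite acyclic complex, and its Tate complex is acyclic.
Hence the two classes cancel by $d_{2^\ell-1}$.
This happens before $E_8$ if $\ell \leq 3$, and after $E_9$ if $\ell \geq 4$.
\end{Proof}

Next we enlarge the coefficients of $\Hom(B,K_*)$ so that only one class is left.
Let $\bar{B}=\bigoplus_{s\geq1}B_s$, and let
$$
M=\bigoplus_{j\geq0}\bar{B}^{\otimes j}
$$
be the cobar construction.
The summand $B_{l_1}{\otimes}\cdots{\otimes}B_{l_j}$, with $l=l_1+\dots+l_j$, has homological degree $l-j$.
We give it filtration $8j-l$.

Let $W=\Hom(B,M)$ be the twisted $\Hom$ complex.
Its differential is $\partial'+\delta$, where $\partial'$ is induced by the differential of $B$ in the source and in each factor of the target, and where, for $\varphi : B \to \bar{B}^{\otimes j}$,
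$$
\delta\varphi=(\mathrm{pr}{\otimes}\varphi)\Delta+\sum_{i=1}^{j}(1^{\otimes(i-1)}{\otimes}\bar{\Delta}{\otimes}1^{\otimes(j-i)})\varphi .
$$
Here $\mathrm{pr} : B \to \bar{B}$ is the projection and $\bar\Delta$ is the reduced coproduct.
We filter $W$ by
$$
F^fW=\{\,\varphi \mid \varphi(B_s) \subset F^{f-s}M \ \text{for all } s\,\}.
$$
A component of type $(s,j,l)$ then has filtration $f=s-l+8j$ and homological degree $7j-f$.
The map $\partial'$ raises the filtration by $1$, and $\delta$ raises it by $8$.

\begin{Prop}\label{prop:gorenstein}~
$E_9^f(W)=0$ for $f \neq w$.
\end{Prop}
\begin{Proof}~
Each subquotient $F^gW/F^fW$ is bounded below, involves finitely many $j$ in each homological degree, and involves finitely many homological degrees for each $j$.
So, if $\delta$ is omitted, its Tate complex is the product of those for the separate values of $j$.
Since $\delta$ raises the filtration by $8$, it does not affect the terms up to $E_8$, and it is simply added to $d_8$.
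By Lemma \ref{lem:kunneth} and Proposition \ref{prop:bar}, we obtain
$$
E_8^f(W)=\prod_{j\geq0}\Hom(Q,\bar{Q}^{\otimes j})^{f-8j},\qquad d_8=\delta,
$$
where the superscript on $\Hom$ is the value of $s-l$.
The map induced by $\delta$ is given by the same formula for the coalgebra $Q$: this holds on $E_1$, and passes to each later term by taking homology.

Since $Q$ has finite rank for each $s$, duality turns this into the standard complex $\Hom(\bar{\Pi}^{\otimes j},\Pi)$ which computes $\Ext_\Pi(K_*,\Pi)$.
Thus
$$
E_9^f(W)=\prod_{j\geq0}\Ext^j_{\Pi}(K_*,\Pi)^{f-8j}.
$$
For a factor $K_*[\chi]/(\chi^{2^\ell})$ of $\Pi$, this $\Ext$ is the socle.
It has rank one, with $j=0$ and $s-l=2^\ell-1$, so that $f=2^\ell-1$.
For a factor $K_*[\chi,\psi]/(\psi^2)$, it is the tensor product of $\Ext^1_{K_*[\chi]}(K_*,K_*[\chi])$ and the socle of $K_*[\psi]/(\psi^2)$.
It has rank one, with $j=1$ and $s-l=-1+1=0$, so that $f=8$.
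By the K\"unneth formula, $\Ext_\Pi(K_*,\Pi)$ has rank one and lies in filtration $w$.
\end{Proof}

\begin{Cor}\label{cor:ghost}~
For $f \leq w$, the projection induces the zero map
$$
\colim_{g\to-\infty}H_*\bigl(T(F^gW/F^{f+8}W)\bigr) \longrightarrow \colim_{g\to-\infty}H_*\bigl(T(F^gW/F^fW)\bigr).
$$
\end{Cor}
\begin{Proof}~
Let $\theta \in TF^gW$ with $D\theta \in TF^{f+8}W$.
If $g<f$, then $\theta$ represents a class in $E_9^g(W)$, which is zero since $g<w$.
So we can add a boundary to $\theta$ and move it into $TF^{g+1}W$.
After finitely many steps it lies in $TF^fW$.
\end{Proof}

Note that no convergence of the spectral sequence of $W$ has been used.

\section{Proof of Theorem \ref{thm:general}}\label{sec:topology}
\par\noindent
Let $\Gamma$ be a well-pointed topological monoid modelling $\Omega X$, and let $P^k\Gamma$ be the $k$-th stage of the bar construction $P^\infty\Gamma \simeq X$.
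We use Ganea's criterion in the following form (see \cite{CLOT,Iwase}).

\begin{Fact}\label{fact:ganea}~
$\cat X \leq k$ if and only if $P^k\Gamma \to X$ has a homotopy section.
Moreover $\cat(P^k\Gamma) \leq k$.
\end{Fact}

We first lift the complexes of Section \ref{sec:algebra} to spectra.
All constructions are made in $\infty$-categories \cite{Lurie}, and `$p$-connective' means that $\pi_i=0$ for $i<p$.

The Whitehead tower $\tau_{\geq*}$ is a lax symmetric monoidal functor from spectra to filtered spectra.
So $\one=\tau_{\geq*}MU$ is a commutative algebra in filtered spectra with $C_2$-action.
Let $\mathcal D$ be its category of modules; it contains $\bK=\tau_{\geq*}K$.
We write $\bY_{\geq q}$ for the stages of $\bY \in \mathcal D$, and
$$
\bY[q,q')=\bY_{\geq q}/\bY_{\geq q'}.
$$
For a pointed even space $Z$, let $\nu Z=\tau_{\geq*}(MU{\wedge}Z)$.
If the action is forgotten, this is a sum of shifts of $\one$.
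Hence the natural equivariant maps give equivalences
\begin{equation}\label{eq:even}
\nu Z \otimes \nu Z' \simeq \nu(Z{\wedge}Z'),\qquad \Hom(\nu Z,\bK) \simeq \tau_{\geq*}F(Z,K),
\end{equation}
where $F(Z,K)$ is the function spectrum.

The associated graded objects $\gr\one$ and $\gr\bK$ consist of the Eilenberg-Mac\,Lane spectra $\Sigma^qH\pi_q$.
They are therefore determined, with all their structure, by their homotopy groups.
In particular $\gr\bK$ is a commutative $\gr\one$-algebra.
Its modules are the objects with $C_2$-action in the derived $\infty$-category of graded $K_*$-modules.
The $q$-th piece of the module given by a complex is the $q$-fold suspension of the spectrum of its part of internal degree $q$.

The functor $\gr$ is symmetric monoidal and preserves limits, colimits and internal $\Hom$.
So the {\it reduction} $\red\bY=\gr(\bY{\otimes}\bK)$ is symmetric monoidal and preserves colimits, and for modules $\bY$, $\bY'$ over an algebra $\bA$ we have
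\begin{equation}\label{eq:reduction}
\gr\Hom_{\bA}(\bY,\bY'{\otimes}\bK) \simeq \RHom_{\red\bA}(\red\bY,\red\bY').
\end{equation}
The reduction of $\nu Z$ is $\widetilde{K}_*(Z)$, in homological degree $0$.

We now consider objects of $\mathcal D$ with a second decreasing filtration, written as a superscript, and with the usual tensor product of filtered objects.
The formula \eqref{eq:reduction} holds for these as well.
We regard $\one$ and $\bK$ as constant for $f \leq 0$ and zero for $f>0$.
We write $\bY(p)^f=\bY^{f-p}$, so that there is a natural map $\bY \to \bY(p)$ for $p \geq 0$.

The filtered monoid $\{1\} \subset \Gamma$ gives an augmented filtered algebra $\bA$ with
$$
\bA^f=0 \ \ (f>0),\qquad \bA^0=\one,\qquad \bA^f=\nu(\Gamma_+) \ \ (f<0).
$$
Let $\bI$ be the fibre of $\bA \to \one$, as a bimodule.
Let $\bI_j=\bI\otimes_{\bA}\cdots\otimes_{\bA}\bI$ with $j$ factors, and $\bI_0=\bA$.
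The map $\bI \to \bA$ on the last factor gives $\bI_{j+1} \to \bI_j$.
We define the left $\bA$-module $\bM$ as the colimit of
\begin{equation}\label{eq:zigzag}
\bI_0 \longleftarrow \bI_1 \longrightarrow \bI_1(8) \longleftarrow \bI_2(8) \longrightarrow \bI_2(16) \longleftarrow \bI_3(16) \longrightarrow \cdots .
\end{equation}
Mapping all terms after the first two to zero, we factor the augmentation as $\bA \to \bM \to \one$.
Put
$$
\bV=\Hom_{\bA}(\one,\bA{\otimes}\bK)^{-1},\qquad
\bW=\Hom_{\bA}(\one,\bM{\otimes}\bK),\qquad
\bC=\Hom_{\bA}(\one,\bK).
$$
Here $\bV$, the stage $f=-1$, is an object of $\mathcal D$, while $\bW$ and $\bC$ keep the second filtration.
We have maps $\bV \to \bW^{-1}$ and $\bW \to \bC$.
Let $\bC_k=\bC^0/\bC^{k+1}$.

\begin{Prop}\label{prop:lift}~
These objects have the following properties.
\begin{itemize}
\item[i)] $\bC^g=\bC^0=\lim_k\bC_k$ for $g \leq 0$, and $\bC^s/\bC^{s+1} \simeq \Sigma^{-s}\tau_{\geq*}F({\wedge}^s\Gamma,K)$ for $s \geq 0$.
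Thus $(\bC_k)_{\geq q}$ is $(q-k)$-connective.
Its colimit as $q \to -\infty$ is $F(P^k\Gamma_+,K)$, with $C_2$ acting through $K$.
\item[ii)] The associated graded of $\bV \to \bC^0$ is the map $\RHom_U(K_*,U) \to \RHom_U(K_*,K_*)$ induced by the augmentation.
\item[iii)] $\gr\bW$ is the filtered complex $W$ of Section \ref{sec:algebra}.
\end{itemize}
\end{Prop}
\begin{Proof}~
i) We have $\bC=\Hom(\bB,\bK)$ with $\bB=\one\otimes_{\bA}\one$, and so $\bC^f=\Hom(\bB^{-\infty}/\bB^{1-f},\bK)$.
The associated graded of $\bA$ for the second filtration is the square-zero extension of $\one$ by $\nu\Gamma$, placed in $f=-1$.
Hence $\bB^f=0$ for $f>0$ and $\bB^{-s}/\bB^{1-s} \simeq \Sigma^s(\nu\Gamma)^{\otimes s}$.
As $q \to -\infty$, the object $\bB^{-k}$ becomes $MU{\wedge}P^k\Gamma_+$, because the simplices of the nerve of $\Gamma$ with at most $k$ entries different from $1$ form its $k$-skeleton.
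Now i) follows from \eqref{eq:even}.

ii) The reduction of $\bA$ is $U$, filtered by $F^1=0$, $F^0=K_*$ and $F^{-1}=U$.
The bar resolution $U{\otimes}B$ is a filtered resolution of $K_*$ built from free modules.
Every map from $B$ to $U$ or to $K_*$ has filtration at least $-1$.
So ii) follows from \eqref{eq:reduction}.

iii) Let $A$ be the cobar construction on $B$, regarded as an algebra and filtered by $-l$ instead of $8j-l$.
The counit $A \to U$ is a filtered quasi-isomorphism.
Indeed, on associated graded objects it is an isomorphism for $l \leq 1$, and for $l \geq 2$ its source is $\bar{U}^{\otimes l}$ tensored with $l-1$ copies of the acyclic complex $K_* \to K_*$.
So we may use $A$ as the reduction of $\bA$.

The augmentation ideal $I=\bar{B}{\otimes}A$ is built from free filtered right $A$-modules by attaching $B_1,B_2,\dots$ in turn.
Therefore $\bI_j$ reduces to the ordinary power $I^j=\bigoplus_{i\geq j}\bar{B}^{\otimes i}$, and all maps in \eqref{eq:zigzag} reduce to inclusions.
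A summand of $\bar{B}^{\otimes i}$ with given $l$ lies in $F^f(I^j(8j))$ exactly when $j \leq i$ and $8j-l \geq f$.
These $j \geq 0$ form an interval, which is non-empty exactly when $8i-l \geq f$.
The summand lies in $F^f(I^{j+1}(8j))$ exactly when both $j$ and $j+1$ are in this interval.
Hence the natural map from the homotopy colimit to $M$ is a filtered quasi-isomorphism, and $\red\bM \simeq M$.

Finally, the acyclic twisted tensor product $A{\otimes}B$ is a filtered resolution of $K_*$ built from free $A$-modules, and $\Hom_A(A{\otimes}B,M)=W$ as filtered complexes.
All these models and comparison maps are natural in $U$, hence equivariant.
So iii) follows from \eqref{eq:reduction}.
\end{Proof}

Now fix $u$ with $1 \leq u \leq 2m-1$, and put
$$
q_0=r-d,\qquad q_1=q_0+2u.
$$
Both are even.
For $k \geq r$ we consider the map of spectra with $C_2$-action
$$
\Phi_k : \bV[q_0,q_1) \longrightarrow \bC_k[q_0,q_1).
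$$

\begin{Prop}\label{prop:injective}~
We have $\bV[q_0,q_1) \simeq \Sigma^{-d}H\F$.
If $r \leq k<r+2u$ and $\cat X \leq k$, then $\Phi_k$ has an equivariant left inverse.
\end{Prop}
\begin{Proof}~
By Proposition \ref{prop:witt}, $U$ is polynomial on $r$ generators whose degrees add up to $-q_0$.
The Koszul resolution shows that $\Ext_U(K_*,U)$ is free over $K_*$ on one class in $\Ext^r$ of internal degree $q_0$.
It also shows that this module maps isomorphically onto $\Ext^r_U(K_*,K_*)$, and that $\Ext^s_U(K_*,K_*)=0$ for $s>r$.
A class in $\Ext^s$ of internal degree $q$ contributes to $\pi_{q-s}$ of the $q$-th layer.
Since $q_1-q_0 \leq 4m-2=|v|$, Proposition \ref{prop:lift} ii) gives $\bV[q_0,q_1) \simeq \Sigma^{-d}H\F$ and an isomorphism
\begin{equation}\label{eq:bottom}
\pi_{-d}\bV[q_0,q_1) \overset{\cong}\longrightarrow \pi_{-d}\bC^0[q_0,q_1).
\end{equation}

Firstly, we construct a map out of $\bC_k[q_0,q_1)$.
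The manifold $X$ is the regular level set $\{Z \in {\mathbb H}^{n\times r} \mid Z^*Z=1\}$, so its normal bundle is trivial and there is a stable map $S^d \to X$ of degree one.
By Fact \ref{fact:ganea}, it lifts to a stable map $\sigma : S^d \to P^k\Gamma$.
Consider the equivariant composition
$$
(\bC_k)_{\geq q_0} \longrightarrow F(P^k\Gamma_+,K) \overset{\sigma^*}\longrightarrow \Sigma^{-d}K .
$$
Its source is $(r-k-d)$-connective, and $\tau_{\geq r-k}K=\tau_{\geq0}K$ because $0 \leq k-r<|v|$.
So it lifts to $\Sigma^{-d}\tau_{\geq0}K$, and we project this to $\Sigma^{-d}H\F$.
The spectrum $(\bC_k)_{\geq q_1}$ is $(1-d)$-connective, since $k<r+2u$.
Hence we obtain an equivariant map
$$
\epsilon : \bC_k[q_0,q_1) \longrightarrow \Sigma^{-d}H\F .
$$

Secondly, we show that $\epsilon\Phi_k$ is an equivalence.
By \eqref{eq:bottom}, it suffices to find an element of $\pi_{-d}(\bC^0_{\geq q_0})$ on whose image $\epsilon$ is non-zero.
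The ring $H^*(X;{\mathbb Z})$ is exterior on $r$ generators.
As it is torsion free, they lift to reduced $MU$-cohomology.
Let $c \in K^d(X)$ be the image of the product of these lifts.
Then $\sigma^*(c|_{P^k\Gamma})=1 \in K_0$.
Since $\cat(P^{r-1}\Gamma)<r$, the class $c$ vanishes on $P^{r-1}\Gamma$, and so comes from $\pi_{-d}F(P^\infty\Gamma/P^{r-1}\Gamma,K)$.
By Proposition \ref{prop:lift} i), the cofibre of
$$
\bC^r_{\geq q_0} \longrightarrow F(P^\infty\Gamma/P^{r-1}\Gamma,K)
$$
is a limit of finite extensions of the spectra $\Sigma^{-s}\tau_{<q_0}F({\wedge}^s\Gamma,K)$ with $s \geq r$.
Its homotopy therefore vanishes in degrees $\geq q_0-r=-d$.
Thus $c$ lifts to $\pi_{-d}(\bC^r_{\geq q_0})$, and the image of the lift in $\pi_{-d}(\bC^0_{\geq q_0})$ is the required element.
\end{Proof}

Since $(H\F)^{tC_2}$ has non-zero homotopy, the following lemma obstructs such a left inverse.

\begin{Lem}\label{lem:key}~
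If $k<w-8(u-1)$, then $\Phi_k^{tC_2}$ is zero on homotopy groups.
\end{Lem}
\begin{Proof}~
Put
$$
{\mathcal T}^f[q,q')=\colim_{g\to-\infty}\pi_*\Bigl(\bigl((\bW^g/\bW^f)[q,q')\bigr)^{tC_2}\Bigr),
$$
where the colimit is taken after the Tate construction.
For even $q<q_1$ there is an exact sequence, natural in $f$,
$$
{\mathcal T}^f[q+2,q_1) \longrightarrow {\mathcal T}^f[q,q_1) \longrightarrow {\mathcal T}^f[q,q+2).
$$
The complex $W$ is concentrated in even internal degrees.
So by Proposition \ref{prop:lift} iii), the last group is, up to a shift, the part of internal degree $q$ of $\colim_gH_*(T(F^gW/F^fW))$.
By Corollary \ref{cor:ghost}, the map ${\mathcal T}^{f+8}[q,q+2) \to {\mathcal T}^f[q,q+2)$ is zero for $f \leq w$.
Hence, for $f \leq w$, the image of ${\mathcal T}^{f+8}[q,q_1)$ in ${\mathcal T}^f[q,q_1)$ comes from ${\mathcal T}^f[q+2,q_1)$.

We apply this with $(f,q)=(w-8i,\,q_0+2i)$ for $i=0,\dots,u-1$.
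Since ${\mathcal T}^f[q_1,q_1)=0$, the middle map in
$$
\pi_*\bigl(\bV[q_0,q_1)^{tC_2}\bigr) \to {\mathcal T}^{w+8}[q_0,q_1) \to {\mathcal T}^{w-8(u-1)}[q_0,q_1) \to \pi_*\bigl(\bC_k[q_0,q_1)^{tC_2}\bigr)
$$
is zero.
The first map is induced by $\bV \to \bW^{-1}$.
The last is induced by $\bW \to \bC$; it is defined because $w-8(u-1) \geq k+1$ and $\bC^g=\bC^0$ for $g \leq 0$.
The composition is the map induced by $\Phi_k^{tC_2}$.
\end{Proof}

Let $k=\min\{w-8(u-1),\,r+2u\}-1$.
If $k<r$, then $\cat X>k$ by the cup-length.
If $k \geq r$, then $\cat X>k$ by Proposition \ref{prop:injective} and Lemma \ref{lem:key}.
This proves Theorem \ref{thm:general}.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:stiefel}}
\par\noindent
Put $e=w-r$.
As the lengths of the chains add up to $r$, a chain of length $1$, $2$, $3$ or $4$ contributes $0$, $1$, $4$ or $4$ to $e$, respectively.
We first choose $u$.

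\begin{Prop}\label{prop:optimise}~
If $e \geq 0$, then $\cat(X_{n,r}) \geq r+\min\{\lceil e/5\rceil,\,4m-2\}$.
\end{Prop}
\begin{Proof}~
If $e<10(2m-1)$, take $u=\lfloor e/10\rfloor+1$ in Theorem \ref{thm:general}.
Then both $e-8(u-1)$ and $2u$ are at least $e/5$.
Otherwise take $u=2m-1$, so that $e-8(u-1) \geq 2u=4m-2$.
\end{Proof}

Firstly, we prove Theorem \ref{thm:main}.
Let $r=n$ and $7m \leq n<14m$, so that $J=[m,N)$ with $8m \leq N<15m$.
Then every chain has length at most $4$.
The largest elements of the chains are the integers $i$ with $N/2 \leq i<N$.
Since $N/2 \geq 4m$, the chain ending in $i$ has length at least $2$ exactly when $2 \mid i$, and at least $3$ exactly when $4 \mid i$.
Hence
$$
e=\bigl(\lceil N/2\rceil-\lceil N/4\rceil\bigr)+3\bigl(\lceil N/4\rceil-\lceil N/8\rceil\bigr),
$$
which gives the following values:
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}
\hline
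$N \bmod 8$ & $0$ & $1$ & $2$ & $3$ & $4$ & $5$ & $6$ & $7$
\\\hline
$e-5\lfloor N/8\rfloor$ & $0$ & $0$ & $0$ & $1$ & $1$ & $4$ & $4$ & $5$
\\\hline
\end{tabular}
\end{center}
\smallskip
Thus $\lceil e/5\rceil=\lceil (N-2)/8\rceil \leq 2m \leq 4m-2$, and Proposition \ref{prop:optimise} yields
$$
\cat(Sp(n)) \geq n+\lceil (n+m-2)/8\rceil .
$$
For $n \geq 14$ we have $m \geq 2$, and this is at least $9n/8$.
For $2 \leq n \leq 13$, the inequality $\cat(Sp(n)) \geq 9n/8$ follows from $\cat(Sp(2))=3$ \cite{Schweitzer} and the bound $n+2$ of \cite{IM}.
This proves Theorem \ref{thm:main}.

Secondly, we prove Theorem \ref{thm:stiefel}.
Let $p=2r-n=n-2b \geq 2$, and let $m$ be the least power of $2$ with $p<14m$.
Then $N=m+p+2b<16(m+b)$, so again every chain has length at most $4$.
A chain of length $\ell$ thus contributes at least $\ell-1$ to $e$.
The sum of the numbers $\ell-1$ counts the even integers $i$ with $2(m+b) \leq i<N$, and hence
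$$
e \geq (p-m)/2 .
$$
If $p<7$, then $m=1$ and $e>0$, so that $\cat(X_{n,r}) \geq r+1>r+p/12$ by Proposition \ref{prop:optimise}.
If $p \geq 7$, then $7m \leq p$, so that $e/5 \geq 3p/35>p/12$ and $4m-2 \geq 2m>p/7$.
Proposition \ref{prop:optimise} now gives Theorem \ref{thm:stiefel}.

\end{document}
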